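\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Bin}{Bin}

\begin{document}
\title[Giant rigid components in every dimension]{On giant rigid components of random graphs with sliders in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Place $n$ generic points in $\R^d$, confine some of them to affine subspaces (sliders), and join random pairs of points by rigid bars, one at a time. Which part of the structure is rigid? For every $d\ge2$ and every distribution of the dimensions of the sliders, we show that asymptotically almost surely a count of constraints gives, at every step, the exact rank of the rigidity matrix and the exact vertex set of the giant rigid component. We deduce the threshold, the size of the giant component and the order of the transition. This extends and sharpens the planar results of Barr\'e, Lelarge and Mitsche. Without sliders, the giant rigid component is born at the very step at which the $(d+1)$-core has enough edges to be rigid, and from then on it equals the $((d+1)+d)$-core. This proves a conjecture of Lew, Nevo, Peled and Raz, in its hitting-time form.
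\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Take $n$ points in $\R^d$. A point of \emph{type} $j$ may move only inside a fixed $j$-dimensional affine subspace, so that points of type $d$ are free and the others sit on sliders. A bar between two points freezes their distance. When the points and the subspaces are generic, the rigidity of the resulting framework depends only on the types and on the graph of bars. In the plane it is decided by counting edges in subgraphs, by the theorem of Laman~\cite{Laman} and its extension to sliders by Streinu and Theran~\cite{ST}. For $d\ge3$ the analogous counts are necessary but not sufficient.

Suppose now that the bars form the random graph $G(n,c/n)$. For $d=2$ without sliders, Kasiviswanathan, Moore and Theran~\cite{KMT} proved that a giant rigid component appears at $c\approx3.588$ and fills almost all of the $(3+2)$-core. Barr\'e, Lelarge and Mitsche~\cite{BLM} found the threshold in the plane for any proportion $q$ of free points, and showed that the transition is continuous exactly when $q\le1/2$. Both papers rest on the planar counting theorems.

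For general $d$ without sliders, Lew, Nevo, Peled and Raz~\cite[Conjecture~5.1]{LNPR} conjectured that a giant rigid component appears at the $d$-orientability threshold $c_d$ of~\cite{CSW,FR}, and that it equals the $((d+1)+d)$-core. They also proposed a hitting-time version. Krivelevich, Lew and Michaeli~\cite{KLM1,KLM2} obtained a giant rigid component for sufficiently large $c$. The closest earlier result is due to Peled~\cite{Peled}. He proved that for $c<c_d$ no bar is redundant, which gives the subcritical half of the conjecture. For $c>c_d$ he found the rank of the rigidity matrix up to $o(n)$, and showed that the rigidity closure contains a clique on all but $o(n)$ vertices of the $((d+1)+d)$-core. As he points out, for $d\ge3$ this does not produce a giant rigid subgraph, because such a clique may be held together from outside. Gruda and Peled~\cite{GP} showed that a uniform graph with minimum degree at least $d+1$ and the critical number of edges is rigid with probability $\ee^{-o(n)}$.

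We treat every dimension and every distribution of types, and obtain the following.
\begin{itemize}
\item We find the threshold for a giant rigid component, its limiting size, and a criterion for the transition to be continuous.
\item We determine the rank and the giant rigid component exactly, at all steps of the random graph process simultaneously.
\item Without sliders, we prove Conjecture~5.1 of~\cite{LNPR} and its hitting-time version.
\item We determine the rigidity closure exactly away from the jumps. For $c<c_d$ this confirms a conjecture made in~\cite{Peled}.
\end{itemize}
We do not address the question on global rigidity that is also raised in~\cite{LNPR}.

The proof plays two facts against each other. First, in a graph whose small subgraphs are sparse, genericity forces a stress that leaves the rigidly moving part to spread over a linear number of further vertices. Second, a new random edge is unlikely to be redundant unless it falls inside a large rigidly moving set. Since the last edge of a random graph is a uniform choice among its edges, stresses cannot leave the rigidly moving part at all. The idea of looking for large cliques in a dense closure comes from~\cite{LNPR}. Detecting a linear-sized obstruction with random edges is used for orientability in~\cite{Lelarge,BLM}.

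Section~\ref{sec:defs} contains the definitions and the statements. Section~\ref{sec:det} is deterministic, and Section~\ref{sec:stress} locates the stresses of the random graph. Section~\ref{sec:backbone} turns this into an exact description, assuming a uniqueness property. The theorems are proved in Sections~\ref{sec:core}--\ref{sec:closure}. A technical lemma on cores is left to Section~\ref{sec:lemma}.

\section{Definitions and statements of results}\label{sec:defs}

The dimension $d\ge2$ is fixed, and $D=\binom{d+1}2$. Graphs $G=(V,E)$ are simple and $|V|=n$. Each vertex has a type $t(v)\in\{1,\dots,d\}$, and a vertex of type less than $d$ is called a \textbf{slider}. For $S\subseteq V$ we put $t(S)=\sum_{v\in S}t(v)$. We write $e(S)$ for the number of edges inside $S$, and $e(S,S')$ for the number of edges between disjoint sets $S$ and $S'$.

Give each vertex a position $p(v)\in\R^d$ and a $d\times t(v)$ matrix $L_v$, all entries being algebraically independent over $\mathbb Q$. A \textbf{motion} is a map $w:V\to\R^d$ with $w(v)$ in the column space of $L_v$ for every $v$. Each pair $uv$ defines a linear form on motions,
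\[
r_{uv}(w)=\langle p(u)-p(v),\,w(u)-w(v)\rangle .
\]

\begin{definition}
A \textbf{flex} of $G$ is a motion $w$ with $r_f(w)=0$ for all $f\in E$. A pair $f$ is \textbf{implied} by $G$ if $r_f$ vanishes on all flexes. The rank $\rk(G)$ is the rank of $(r_f)_{f\in E}$. A \textbf{stress} is a vector $\omega\in\R^E$ with $\sum_f\omega_fr_f=0$, and an edge is \textbf{stressed} if some stress is nonzero on it. The space of stresses has dimension $s(G)=|E|-\rk(G)$.
\end{definition}

A \textbf{screw} is an infinitesimal isometry $\theta(x)=Jx+b$ of $\R^d$, with $J$ skew-symmetric. Screws form a space of dimension $D$. We abbreviate $\theta(p(v))$ to $\theta(v)$.

\begin{definition}
$G$ is \textbf{rigid} if every flex agrees on $V$ with a screw, and \textbf{pinned} if its only flex is zero. A set $S$ is a \textbf{rigid block} (a \textbf{pinned block}) if the induced subgraph $G[S]$ is rigid (pinned). A \textbf{rigid component} is a maximal rigid block.
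\end{definition}

Without sliders this is the usual generic rigidity in $\R^d$~\cite{AR}. For $d=2$ it is the notion used in~\cite{BLM}, by~\cite{ST}.

In the probabilistic setting, the types are independent, and type $j$ has probability $q_j$, which does not depend on $n$. Independently, every pair of vertices gets a uniform label in $[0,n]$. The pairs with label at most $c$ form a graph $G(c)$, distributed as $G(n,c/n)$, and the $m$ pairs with the smallest labels form the graph $G_m$. An event holds a.a.s.\ if its probability tends to $1$ as $n\to\infty$.

Let $Q(\xi,j)=\PP(\Poi(\xi)\ge j)$, and define
\[
\psi(\xi)=\sum_{j=1}^dq_j\,\E(\Poi(\xi)-j)^+,\qquad
\Phi_c(\xi)=\psi(\xi)-\frac{\xi^2}{2c},\qquad
c^*=\inf_{\xi>0}\frac{\xi^2}{2\psi(\xi)} .
\]
Note that $\psi'(\xi)=\sum_jq_jQ(\xi,j)$. Let $\phi(c)$ be the maximum of $\Phi_c$ on $[0,\infty)$, and let $\xi_-(c)$ and $\xi_+(c)$ be its smallest and largest maximizers. Then $\xi_+(c)=0$ for $c<c^*$ and $\xi_-(c)>0$ for $c>c^*$.

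We call $c$ \textbf{regular} if $\xi_-(c)=\xi_+(c)$. For $c<c'$ the function $\Phi_{c'}-\Phi_c$ is strictly increasing, so $\xi_+(c)\le\xi_-(c')$. Hence all but countably many $c$ are regular. Since limits of maximizers are maximizers, $\xi_-(c)$ and $\xi_+(c)$ are the left and right limits at $c$ of either function.

\begin{theorem}\label{thm:size}
Let $R_n(c)$ be the largest size of a rigid component of $G(c)$, and $R_n^C(c)$ the largest size of a connected rigid block. For every $c>0$,
\[
\frac{\xi_-(c)}c-o_p(1)\le\frac{R_n^C(c)}n\le\frac{R_n(c)}n\le\frac{\xi_+(c)}c+o_p(1).
\]
In particular, a.a.s.\ there is a giant rigid component if $c>c^*$, and there is none if $c<c^*$.
\end{theorem}

We say that the transition is continuous if $\xi_+(c^*)=0$.

\begin{theorem}\label{thm:cont}
The transition is continuous if and only if $\psi(\xi)<q_1\xi^2/2$ for all $\xi>0$, and then $c^*=1/q_1$. It is continuous if $q_1=\max_jq_j$, and discontinuous if $q_1=0$ or $q_2>q_1$.
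\end{theorem}

\begin{remark}
For $d=2$ and $q_2=q$ these statements give the threshold and the tricritical point $q=1/2$ of~\cite{BLM}. They also give the size. Here $\psi''$ is unimodal, so every $c>c^*$ is regular and $R_n(c)/n\to1-\ee^{-\xi}-q\xi\ee^{-\xi}$, where $\xi$ is the largest solution of $\xi=c\psi'(\xi)$. This is the density of the $2.5+1.5$-core computed in~\cite{BLM}.

In higher dimension there can be a second transition. If $q_1=q_d=1/2$, the giant component appears continuously at $c^*=2$. Without a later jump, every $\xi>0$ would maximize $\Phi_c$ for $c=\xi/\psi'(\xi)$, and this ratio would be increasing. For large $d$ it is not: it is about $1.8d$ at $\xi=0.9d$ and about $1.1d$ at $\xi=1.1d$.
\end{remark}

Theorem~\ref{thm:size} comes from an exact relation between rigidity and orientability.

\begin{definition}
The \textbf{excess} of $S\subseteq V$ is $\ex(S)=e(S)-t(S)$, and $h(G)=\max_S\ex(S)\ge0$. The excess is supermodular, so there is a largest set attaining this maximum. We denote it by $T(G)$.
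\end{definition}

By Hall's theorem, $h(G)$ is the least number of edges whose deletion allows an orientation with in-degree at most $t(v)$ at every $v$. Counting dimensions gives
\begin{equation}\label{eq:count}
s(G)\ge s(G[S])\ge\ex(S),
\end{equation}
with equality on the right if and only if $S$ is a pinned block. If there are no sliders and $|S|\ge d$, then
\begin{equation}\label{eq:countfree}
s(G)\ge s(G[S])\ge\ex(S)+D,
\end{equation}
with equality on the right if and only if $S$ is a rigid block.

\begin{theorem}\label{thm:sliders}
Let $q_d<1$. A.a.s., for every $0\le m\le\binom n2$:
\begin{itemize}
\item[(a)] $\rk(G_m)=m-h(G_m)$;
\item[(b)] $T(G_m)$ is a pinned block, and it contains every pinned block and every rigid block with more than $3D$ vertices.
\end{itemize}
\end{theorem}

Without sliders, the answer is expressed through cores.

\begin{definition}
The $(d+1)$-\textbf{core} $C=C(G)$ is the largest set inducing a subgraph of minimum degree at least $d+1$. The $((d+1)+d)$-\textbf{core} $C^+$ is obtained from $C$ by repeatedly adding a vertex with at least $d$ neighbours in the current set.
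\end{definition}

\begin{theorem}\label{thm:core}
Let $q_d=1$, and let $\tau$ be the first $m$ for which $C=C(G_m)$ is nonempty and $e(C)\ge d|C|-D$. A.a.s., for every $0\le m\le\binom n2$:
\begin{itemize}
\item[(a)] if $m<\tau$, then $\rk(G_m)=m$ and no rigid block has more than three vertices;
\item[(b)] if $m\ge\tau$, then $C$ is a rigid block, $C^+$ is the only rigid component with more than three vertices, and $\rk(G_m)=m-e(C)+d|C|-D$.
\end{itemize}
Moreover, a.a.s.\ the core of $G_\tau$ is minimally rigid, and $2\tau/n\to c^*$ in probability.
\end{theorem}

In this case $c^*$ is the $d$-orientability threshold $c_d$. Our last theorem holds with or without sliders.

\begin{theorem}\label{thm:closure}
If $c$ is regular, then a.a.s.\ the pairs implied by $G(c)$ are exactly its edges and the pairs inside $T(G(c))$. If $q_d=1$, this set is a.a.s.\ empty for $c<c^*$ and equal to $C^+$ for $c>c^*$.
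\end{theorem}

The proofs use the following lemma on cores. It does not involve rigidity, and we prove it last.

\begin{lemma}\label{lem:important}
Let $q_d=1$ and fix $c_0$. There is $\beta>0$ such that for all $\alpha,\kappa>0$ there is $\zeta>0$ for which, a.a.s., the following hold in $G=G(c)$ for all $c\le c_0$.
\begin{itemize}
\item[(a)] If $|S|\ge\alpha n$ and $\ex(S)\ge-\zeta n$, then $c\ge c^*-\kappa$ and $|S\cap C|\ge\beta n$.
\item[(b)] If in addition $S\subseteq U$, where $\ex(U)\ge h(G)-\zeta n$ and $e(S,U\setminus S)\le\zeta n$, then $|C\setminus S|\le\kappa n$.
\item[(c)] If $c\ge c^*-\beta$, then every $B\subseteq C$ with $|B|\le\beta n$ meets at least $d|B|$ edges of $G[C]$.
\end{itemize}
\end{lemma}

\section{Properties of (deterministic) generic frameworks}\label{sec:det}

In this section we also allow vertices of type $0$, which have velocity zero in every motion. Put $k=\binom{d+2}2$. We use that complete graphs are rigid, and that so is the complete bipartite graph $K_{a,b}$ for $a,b\ge k$, by a theorem of Bolker and Roth~\cite{BR}. Sliders only remove flexes, so both facts hold for all types.

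\begin{lemma}\label{lem:screw}
A screw $\theta$ is zero if one of the following holds:
\begin{itemize}
\item[(i)] it vanishes at $d$ vertices;
\item[(ii)] $\theta(v_i)$ lies in the column space of $L_{v_i}$ for $D$ distinct sliders $v_i$;
\item[(iii)] $\langle p(u_i)-p(v_i),\theta(u_i)\rangle=0$ for $D$ disjoint pairs $u_iv_i$.
\end{itemize}
\end{lemma}
\begin{proof}
The zero set of a nonzero screw is empty or an affine subspace of dimension at most $d-2$, which gives (i).

The forms $\theta\mapsto\langle a,\theta(x)\rangle$ span the dual of the space of screws, so $D$ of them, given by pairs $(a_i,x_i)$, form a basis. For (ii), consider the linear system $\theta(v_i)=L_{v_i}z_i$ in the unknowns $\theta,z_1,\dots,z_D$. It has only the zero solution when $p(v_i)=x_i$ and the columns of $L_{v_i}$ are independent and orthogonal to $a_i$. The system in (iii) has only the zero solution when $p(u_i)=x_i$ and $p(v_i)=x_i-a_i$. Full column rank for one choice of the parameters implies full column rank for the generic choice.
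\end{proof}

\begin{definition}
A \textbf{body} of $G$ is a maximal set $A$, with $|A|\ge d$, on which every flex $w$ of $G$ agrees with a screw $\theta_A^w$. The \textbf{frozen set} $F=F(G)$ consists of the vertices at which all flexes vanish. We count $F$ as a body whatever its size, with $\theta_F^w=0$.
\end{definition}

The screw $\theta_A^w$ is unique by Lemma~\ref{lem:screw}(i), and every body satisfies
\begin{equation}\label{eq:body}
A=\{v:\ w(v)=\theta_A^w(v)\text{ for every flex }w\}.
\end{equation}
Without sliders, $F$ is empty. All pairs inside a body are implied, and every rigid block with at least $d$ vertices lies in a body. A body need not be a rigid block.

\begin{lemma}\label{lem:bodies}
Let $A\ne A'$ be bodies.
\begin{itemize}
\item[(i)] A vertex with $d$ neighbours in $A$ belongs to $A$.
\item[(ii)] $|A\cap A'|<d$, and at most $2dD$ edges join $A\setminus A'$ to $A'\setminus A$.
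\item[(iii)] If $A$ contains $D$ sliders, then $A=F$.
\end{itemize}
\end{lemma}
\begin{proof}
If $u\in A$ is a neighbour of $v$, then $w(v)-\theta_A^w(v)$ is orthogonal to $p(v)-p(u)$. This gives (i). By~\eqref{eq:body}, the screw $\theta=\theta_A^w-\theta_{A'}^w$ is nonzero for some flex $w$. It vanishes on $A\cap A'$, and $\langle p(u)-p(v),\theta(u)\rangle=0$ for each edge $uv$ with $u\in A$ and $v\in A'$. By Lemma~\ref{lem:screw}, $|A\cap A'|<d$ and the edges in (ii) contain no matching of size $D$. By (i) they form a graph of maximum degree less than $d$. This proves (ii). Part (iii) follows from Lemma~\ref{lem:screw}(ii).
\end{proof}

By (ii), for fixed $\delta>0$ and large $n$ at most $2/\delta$ bodies have $\delta n$ or more vertices.

\begin{lemma}\label{lem:implied}
Fix $\eta\in(0,1)$. For large $n$, at most $\eta n^2$ implied pairs lie in no body with at least $\eta^kn$ vertices.
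\end{lemma}
\begin{proof}
Otherwise, by convexity, the graph formed by these pairs satisfies
\[
\sum_v\binom{\deg v}k\ge n\binom{2\eta n}k\ge\eta^kn\binom nk .
\]
It therefore contains $K_{k,b}$ with $b\ge\eta^kn$. This subgraph is rigid, and every flex of $G$ restricts to a flex of it. So its vertices lie in one body, a contradiction.
\end{proof}

\begin{lemma}\label{lem:dense}
Fix $\kappa>0$ and let $n$ be large. If at most $\kappa^2n^2$ pairs inside a set $A$ are non-edges, then $A$ contains a rigid block $S$, possibly empty, with $|A\setminus S|\le(d+3)\kappa n$.
\end{lemma}
\begin{proof}
We may assume $|A|>(d+3)\kappa n$. At most $2\kappa n$ vertices of $A$ have more than $\kappa n$ non-neighbours in $A$. Among the others choose greedily a clique on $d$ vertices. Together with its common neighbours in $A$ it forms a rigid block, by Lemma~\ref{lem:bodies}(i), and this block misses at most $d\kappa n$ vertices of $A$.
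\end{proof}

The next lemma is the main use of genericity. Without sliders, part (i) says that flexes lie in the kernel of every stress matrix. This fact and its proof by differentiation belong to the theory of global rigidity~\cite{Connelly,GHT}; see~\cite{GJN} for stresses in the presence of linear constraints.

\begin{lemma}\label{lem:stressflex}
Let $\omega$ be a stress and $w$ a flex of $G$, and put $\nu(v)=\sum_u\omega_{uv}(p(v)-p(u))$. For every vertex $v$,
\begin{itemize}
\item[(i)] $\sum_u\omega_{uv}(w(v)-w(u))=0$;
\item[(ii)] $\nu(v)=0$ or $w(v)=0$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $w(v)=L_vz_v$, and let $M=M(p,L)$ be the matrix of the forms $r_f$, $f\in E$, in the coordinates $z$. Its rank is maximal at the generic point, hence constant nearby. So along any smooth curve through $(p,L)$, the vector $z$ extends to a smooth family of kernel vectors. Differentiating $Mz=0$ and multiplying by $\omega^\top$ gives $\omega^\top M'z=0$. Thus, with $\omega$ and $z$ held fixed, all partial derivatives of
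\[
\omega^\top Mz=\sum_{uv\in E}\omega_{uv}\langle p(u)-p(v),\,L_uz_u-L_vz_v\rangle
\]
vanish. The derivative in $p(v)$ is the sum in (i). The derivative in $L_v$ is $\nu(v)z_v^\top$.
\end{proof}

We now fix some notation. Let $\cA$ be a family of bodies with $F\in\cA$, and let $U$ be its union. A pair is \textbf{covered} if it lies inside a member of $\cA$. Let $X$ be the set of vertices that lie in two members of $\cA$ or on an uncovered edge of $G[U]$. Let $Z$ be the set of uncovered stressed edges, let $V(Z)$ be the set of their endpoints, and put
\[
B=V(Z)\setminus U,\qquad Y=V(Z)\setminus(B\cup X).
\]

\begin{lemma}\label{lem:degrees}
Every vertex of $B$ lies on at least $d+1$ edges of $Z$. Every vertex of $Y$ is joined to $B$ by at least two edges of $Z$.
\end{lemma}
\begin{proof}
Take a stress $\omega$ that is nonzero on all stressed edges. By Lemma~\ref{lem:stressflex}(ii), $\nu$ vanishes outside $F$. If $v\in B$, all edges at $v$ are uncovered, and $\nu(v)=0$ is a nontrivial relation among vectors $p(v)-p(u)$. Any $d$ of these are independent, which proves the first claim.

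Let $v\in Y$. It lies in exactly one member $A$, and all its $Z$-neighbours are in $B$. Let $w$ be a flex and $\theta_A^w(x)=Jx+b$. Then
\[
\sum_u\omega_{uv}\bigl(\theta_A^w(v)-\theta_A^w(u)\bigr)=J\nu(v)=0,
\]
because $J=0$ if $A=F$, and $\nu(v)=0$ otherwise. Subtract this from Lemma~\ref{lem:stressflex}(i). Since $w-\theta_A^w$ vanishes on $A$, we get
\[
\sum_{u:\,uv\in Z}\omega_{uv}\bigl(w(u)-\theta_A^w(u)\bigr)=0 .
\]
If $v$ had a single $Z$-neighbour $u$, then \eqref{eq:body} would give $u\in A$, which is false.
\end{proof}

A graph is $\ell$-\textbf{thin} if every set of $j\le\ell$ vertices spans at most $8j/7$ edges.

\begin{lemma}\label{lem:gap}
Suppose that the uncovered edges form an $\ell$-thin graph and that $|B|,|X|\le\ell/4$. Then $|B|\le16|X|$ and $|V(Z)|\le49|X|$.
\end{lemma}
\begin{proof}
We have $|Y|\le2|B|$. Otherwise, by Lemma~\ref{lem:degrees}, $B$ is nonempty, and $B$ together with $2|B|$ vertices of $Y$ is a set of $3|B|$ vertices spanning at least $4|B|$ edges of $Z$. Hence $|V(Z)|\le3|B|+|X|\le\ell$. By Lemma~\ref{lem:degrees} again,
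\[
\tfrac87|V(Z)|\ge|Z|\ge\tfrac32|B|+|Y|\ge|V(Z)|+\tfrac12|B|-|X| .
\]
So $\frac12|B|-|X|\le\frac17(3|B|+|X|)$, that is, $|B|\le16|X|$.
\end{proof}

\begin{corollary}\label{cor:almost}
Let $G$ be $\ell$-thin. Let $R=F$, or let $R$ be any body if there are no sliders. If $|V\setminus R|\le\ell/4$, then all stressed edges lie in $R$, and $R$ is a rigid block. If moreover $R=F$, it is a pinned block.
\end{corollary}
\begin{proof}
Change the type of every vertex of $R$ to $0$. The flexes of the new framework are the flexes of $G$ that vanish on $R$. They include $w-\theta_R^w$ for every flex $w$ of $G$, so the new frozen set is $R$, by~\eqref{eq:body}. Apply Lemma~\ref{lem:gap} to the new framework with $\cA=\{R\}$. Here $X=\emptyset$, so $Z=\emptyset$.

This says that the forms $r_f$, for the edges $f$ not inside $R$, are independent on the motions that vanish on $R$. Hence no stress of $G$ uses such an edge, and every flex of $G[R]$ extends to a flex of $G$. The claims follow.
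\end{proof}

\begin{lemma}\label{lem:smallblocks}
Let $G$ be $\ell$-thin, with all types positive. A rigid block $S$ that is not pinned and has at most $\ell$ vertices has at most $3D$ vertices. Without sliders it has at most three.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:screw}(ii), $S$ has fewer than $D$ sliders. Thus $\frac87|S|\ge e(S)\ge t(S)-D\ge d(|S|-D)$, and $|S|\le\frac73D$. Without sliders, a rigid graph is complete or has at least $d+1$ vertices and $d|S|-D$ edges. In both cases $e(S)\ge2|S|-3$, which exceeds $\frac87|S|$ when $|S|\ge4$.
\end{proof}

\section{Stresses in the random graph process}\label{sec:stress}

\begin{lemma}\label{lem:thin}
For $1\le c\le20\log n$, the graph $G(c)$ is $n/(20c)^8$-thin with probability $1-O(n^{-1/15})$.
\end{lemma}
\begin{proof}
For $j\le n/(20c)^8$, the expected number of $j$-sets spanning more than $8j/7$ edges is at most
\[
(\ee n/j)^j(\ee cj/n)^{8j/7}\le\bigl(9c^{8/7}(j/n)^{1/7}\bigr)^j .
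\]
The base is at most $1/2$, and it is $O(n^{-1/15})$ for $j\le\sqrt n$.
\end{proof}

Fix $c_0\ge1$, and put $\eps=(60c_0)^{-8}$ and $m_0=\lceil c_0n\rceil$. A.a.s.\ $G(c_0)\subseteq G_{m_0-1}$ and $G_{m_0}\subseteq G(3c_0)$, and this last graph is $\eps n$-thin. A.a.s.\ the sum of its squared degrees is $O(n)$, so that by Cauchy--Schwarz
\begin{equation}\label{eq:CS}
\text{any $j$ vertices meet $O(\sqrt{jn})$ edges.}
\end{equation}

Given $\eta\in(0,1)$, put $\delta=\eta^k$. For a graph $G$, let $\cA(G)$ consist of $F(G)$ and the bodies with at least $\delta n$ vertices. We use the notation $U,X,Z,B$ of Section~\ref{sec:det} for this family. It depends only on the space of flexes, so it does not change when covered pairs are added. By Lemma~\ref{lem:bodies}(ii), $|X|$ is bounded in terms of $d$ and $\eta$.

\begin{lemma}\label{lem:exchange}
There is $K=K(c_0)$ such that, for every $\eta$ and all large $n$,
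\[
\PP\bigl(|B(G_m)|>\eps n/8\text{ for some }m\le m_0\bigr)\le K\eta .
\]
\end{lemma}
\begin{proof}
Condition on the types, and write $b_m=|B(G_m)|$ and $u_m=|U(G_m)|$. The set $U$ grows with $m$, and stressed edges remain stressed. Hence
\begin{equation}\label{eq:persist}
b_{m+1}\ge b_m-(u_{m+1}-u_m).
\end{equation}

Let $g\ge0$ be a function of a graph that depends only on its space of flexes. We claim that for $1\le m\le m_0$,
\begin{equation}\label{eq:exchange}
\E[b_m\,g(G_m)]\le6m_0\eta\,\E[g(G_{m-1})].
\end{equation}
Indeed $b_m\le2|Z(G_m)|$, and given $G_m$ the last edge $f_m$ is uniform among the $m$ edges. So the left side is at most $2m\,\E[\mathbf 1\{f_m\in Z(G_m)\}g(G_m)]$. If $f_m\in Z(G_m)$, then $f_m$ is implied by $G_{m-1}$. The two graphs then have the same flexes, so $g(G_m)=g(G_{m-1})$ and $f_m$ is uncovered in $G_{m-1}$. Given $G_{m-1}$, the new edge is implied and uncovered with probability at most $3\eta$, by Lemma~\ref{lem:implied}. This proves~\eqref{eq:exchange}.

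Put $a=\eps/16$. Taking $g=1$ gives $\PP(b_{m_0}>an)\le6m_0\eta/(an)$. Next take
\[
g(G)=\binom n2^{-1}\sum_f\bigl(|U(G+f)|-|U(G)|\bigr),
\]
the sum being over all pairs. Then $g(G_m)\le\E[u_{m+1}-u_m\mid G_m]\le2g(G_m)$. In particular $\sum_{m<m_0}\E g(G_m)\le n$. Since $b_0=0$, \eqref{eq:exchange} gives
\[
\E\sum_{m<m_0}b_m(u_{m+1}-u_m)\le12m_0\eta n .
\]
Suppose that $b_m>2an$ for some $m\le m_0$, while $b_{m_0}\le an$. By~\eqref{eq:persist}, $u$ grows by at least $an$ between time $m$ and the first later time at which $b\le an$. The sum above is then at least $a^2n^2$. By Markov's inequality this has probability at most $12m_0\eta/(a^2n)$.
\end{proof}

The next statement controls the existing stresses together with those that one more edge could create.

\begin{proposition}\label{prop:plus}
Let $\eta,\kappa\in(0,1)$. With probability at least $1-2K\eta/\kappa^2-o(1)$, the following holds for every $G=G(c)$ with $c\le c_0$. One can add to $G$ all but at most $\kappa^2n^2$ of the missing covered pairs so that the resulting graph $G^+$ satisfies $|V(Z(G^+))|\le49|X|$.
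\end{proposition}
\begin{proof}
Call a covered non-edge $f$ of $G$ \emph{bad} if $|B(G+f)|>\eps n/8$. At the first time $m<m_0$ at which $G_m$ has more than $\kappa^2n^2$ bad pairs, the next edge is bad with conditional probability at least $\kappa^2$. By Lemma~\ref{lem:exchange}, such a time exists with probability at most $K\eta/\kappa^2$. So, with the stated probability, each of our graphs $G$ is $\eps n$-thin, has $|B(G)|\le\eps n/8$, and has at most $\kappa^2n^2$ bad pairs.

Add the covered non-edges $f_1,f_2,\dots$ that are not bad, one at a time. They are implied by $G$, so every stress of $G+f_1+\dots+f_j$ is a sum of stresses of the graphs $G+f_i$. Each step therefore adds at most $\eps n/8$ vertices to $B$. By Lemma~\ref{lem:gap} and induction, $|B|\le16|X|$ throughout, because $16|X|+\eps n/8\le\eps n/4$. The same lemma bounds $|V(Z(G^+))|$.
\end{proof}

\begin{corollary}\label{cor:approx}
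For every $\zeta>0$, a.a.s.\ the following hold for all $G=G(c)$ with $c\le c_0$.
\begin{itemize}
\item[(i)] Every body $A$ has $\rk(G[A])\ge t(A)-\zeta n$, and hence $\ex(A)\ge-\zeta n$.
\item[(ii)] If $q_d=1$, the union $U^*$ of the bodies with more than $\eps n$ vertices has $\ex(U^*)\ge h(G)-\zeta n$.
\end{itemize}
\end{corollary}
\begin{proof}
Fix $\kappa$ with $d(d+3)\kappa<\zeta$. We work on the event of Proposition~\ref{prop:plus}, with $\eta$ so small that $d\delta\le\zeta$. The conclusions do not involve $\eta$, so letting $\eta\to0$ shows that they hold a.a.s.

Put $W=X\cup V(Z(G^+))$, a set of bounded size. Let $\omega$ be a stress of $G^+$ and $A\in\cA$. At a vertex of $A\setminus W$, all edges in the support of $\omega$ lie inside $A$. Thus
\begin{equation}\label{eq:restrict}
\sum_{f\subseteq A}\omega_fr_f\quad\text{depends only on the velocities at }W .
\end{equation}

Part (i) is trivial for bodies outside $\cA$. Let $A\in\cA$, and let $f\subseteq A$ be an added pair. Some stress of $G+f$ is nonzero on $f$. By~\eqref{eq:restrict}, $r_f$ is then in the span of the forms of $G[A]$ and the at most $d|W|$ coordinates at $W$. Applying Lemma~\ref{lem:dense} to $G^+$, we get
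\[
\rk(G[A])\ge\rk(G^+[A])-d|W|\ge t(A)-d(d+3)\kappa n-O(1).
\]

For (ii), consider the stresses of $G$ that vanish on $Z(G)$ and for which all the forms in~\eqref{eq:restrict} are zero. They form a subspace of bounded codimension, and each is determined by its restrictions to the members $A$, which are stresses of $G[A]$. Hence
\[
h(G)\le s(G)\le\sum_{A\in\cA}s(G[A])+O(1).
\]
Without sliders the support of a stress has minimum degree at least $3$, so by thinness the members with $|A|\le\eps n$ contribute nothing. There are at most $2/\eps$ other members. By (i), with $\eps\zeta/4$ in place of $\zeta$, each has $s(G[A])\le\ex(A)+\eps\zeta n/4$. They overlap in $O(1)$ vertices, so their excesses sum to at most $\ex(U^*)+O(1)$.
\end{proof}

\section{From bodies to rigid components}\label{sec:backbone}

\begin{definition}
A set $R$, possibly empty, is a \textbf{backbone} of a graph of the process if:
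\begin{itemize}
\item[(B1)] for $q_d<1$, $R$ is a pinned block; for $q_d=1$, $R$ is empty or a rigid block with more than $\max(3,d)$ vertices;
\item[(B2)] every stressed edge lies in $R$;
\item[(B3)] $R$ contains every pinned block, and every rigid block with more than $3D$ vertices (more than three, if $q_d=1$).
\end{itemize}
\end{definition}

In Sections~\ref{sec:core} and~\ref{sec:sliders} we verify the following uniqueness property.
\begin{itemize}
\item[(U)] For all $c_0$ and $\alpha>0$ there is $\gamma>0$ such that a.a.s., for all $c\le c_0$, at most one body of $G(c)$ has $\alpha n$ or more vertices. If $q_d<1$, such a body contains at least $\gamma n$ sliders.
\end{itemize}

\begin{proposition}\label{prop:backbone}
Assume \textup{(U)}. Then a.a.s.\ every graph of the process has a backbone. Moreover, if $c_0$ is a large enough constant, then a.a.s.\ for all $c\ge c_0$ every set $S$ disjoint from the backbone of $G(c)$ has $e(S)\le|S|$.
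\end{proposition}
\begin{proof}
Fix a large constant $c_0$.

\smallskip\noindent\textbf{Case 1: $c\le c_0$.}
Take $\gamma$ from (U) for $\alpha=\eps/4$, and fix $\kappa$ with $(d+3)\kappa<\min(\gamma,\eps/8)$. As before we work on the event of Proposition~\ref{prop:plus}, with $\delta<\eps$, and let $\eta\to0$ at the end.

By (U) for $\alpha=\delta$ and Lemma~\ref{lem:bodies}(iii), $\cA$ has at most one nonempty member. Call it $A$, and put $A=\emptyset$ if there is none. Then $X=\emptyset$, so all stressed edges of $G^+$ lie in $A$. In particular every stress of $G$ is a stress of $G[A]$, and every added pair is implied by $G[A]$ itself.

If $|A|\le\eps n/4$, let $R=F(G[A])$. Otherwise, Lemma~\ref{lem:dense} applied to $G^+$ shows that $G[A]$ has a body $R$ with $|A\setminus R|\le(d+3)\kappa n$. If $q_d<1$, this body contains at least $D$ sliders, so again $R=F(G[A])$. In all cases Corollary~\ref{cor:almost} applies to $G[A]$, and gives (B1) and (B2).

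A pinned block lies in $F(G)\subseteq A$, and hence in $F(G[A])\subseteq R$. A rigid block with more than $\eps n$ vertices lies in a body of $G$, which must be $A$. It then lies in a body of $G[A]$ that shares at least $d$ vertices with $R$, so it lies in $R$. Lemma~\ref{lem:smallblocks} deals with the remaining blocks, and (B3) follows.

\smallskip\noindent\textbf{Case 2: $c\ge c_0$.}
Here we use an expansion argument like the one in~\cite{LNPR}. By Chernoff's bound, a.a.s.\ every set of at least $n/2$ vertices spans more than $dn$ edges of $G(c_0)$, and so contains a stressed edge. The backbone of $G(c_0)$ therefore has more than $n/2$ vertices. Let $R$ be the body of $G(c)$ that contains it; this is $F$ if $q_d<1$.

Call a set $S$ with $|S|\le n/2$ \emph{loose} if each of its vertices has fewer than $d$ neighbours outside $S$. By Lemma~\ref{lem:bodies}(i), $V\setminus R$ is loose in $G(c)$ and in all earlier graphs.

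Let $a$ run over $c_0,2c_0,4c_0,\dots$, up to the first value exceeding $5\log n$. A given $j$-set is loose in $G(a)$ with probability at most $\ee^{-aj/3}$, since $c_0$ is large. So the expected number of nonempty loose sets with at least $n\ee^{-a/4}$ vertices is at most
\[
\sum_{j\ge\max(1,\,n\ee^{-a/4})}\ee^{(1-a/12)j}=O(n^{-1/13}).
\]
Next consider sets that are loose in $G(a)$, are connected in $G(2a)$, and span more edges than vertices in $G(2a)$. Their expected number is at most
\[
\sum_j\binom nj\,j^{j+2}\,(2a/n)^{j+1}\ee^{-aj/3}=O(a/n).
\]
Thus a.a.s.\ there are no sets of either kind, for any $a$. By Lemma~\ref{lem:thin}, a.a.s.\ each $G(2a)$ is $\ell$-thin with $\ell=n/(40a)^8$.

Now let $a\le c\le2a$. Then $|V\setminus R|<n\ee^{-a/4}\le\ell/4$, so Corollary~\ref{cor:almost} gives (B1) and (B2). A rigid block not contained in $R$ is not pinned and has fewer than $|V\setminus R|+d\le\ell$ vertices, so Lemma~\ref{lem:smallblocks} gives (B3). Each component of $G(2a)[V\setminus R]$ is loose in $G(a)$ and so has at most one cycle, which proves the last assertion. For the last value of $a$ we have $R=V$, and $V$ remains a backbone from then on.
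\end{proof}

\section{Proof of Theorem~\ref{thm:core}}\label{sec:core}

Let $q_d=1$. We first verify (U). Apply Lemma~\ref{lem:important} with $\kappa=\beta/2$; we may assume $\zeta<\alpha/2$. Let $A$ be a body with $|A|\ge\alpha n$. By Corollary~\ref{cor:approx}(i), $\ex(A)\ge-\zeta n$. Thinness then forces $|A|>\eps n$, so $A\subseteq U^*$. By Lemma~\ref{lem:bodies}(ii) and~\eqref{eq:CS}, $e(A,U^*\setminus A)=o(n)$. Corollary~\ref{cor:approx}(ii) and Lemma~\ref{lem:important}(a),(b) now give $|A\cap C|\ge\beta n$ and $|C\setminus A|\le\beta n/2$. Two such bodies would share $\beta n/2$ vertices, so (U) holds.

By Proposition~\ref{prop:backbone}, a.a.s.\ every graph $G=G(c)$ of the process has a backbone $R$. Suppose $R\ne\emptyset$. By (B1), (B2) and~\eqref{eq:countfree},
\begin{equation}\label{eq:sR}
s(G)=\ex(R)+D .
\end{equation}
We claim that $C\neq\emptyset$ and that $B=C\setminus R$ meets at least $d|B|$ edges of $G[C]$.

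If $c\le c_0$, then $|R|>\eps n$ by Lemma~\ref{lem:smallblocks}, and $\ex(R)\ge h(G)-D$ by~\eqref{eq:count} and~\eqref{eq:sR}. Apply Lemma~\ref{lem:important}(a),(b) with $S=U=R$ and any fixed $\kappa\le\beta$. We get
\begin{equation}\label{eq:late}
c\ge c^*-\kappa,\qquad C\ne\emptyset,\qquad|B|\le\beta n,
\end{equation}
and Lemma~\ref{lem:important}(c) gives the claim. If $c\ge c_0$, then $C\ne\emptyset$ because $G$ has more than $dn$ edges, and $B$ meets at least $(d+1)|B|-e(B)\ge d|B|$ edges of $G[C]$.

The claim gives $\ex(R\cup C)\ge\ex(R)$. By~\eqref{eq:countfree} and~\eqref{eq:sR}, $R\cup C$ is a rigid block, so $C\subseteq R$ by (B3).

The vertices of $R\setminus C$ can be deleted from $R$ one at a time, each having at most $d$ neighbours left when it is deleted. So $\ex(C)\ge\ex(R)$, with equality only if each has exactly $d$. By~\eqref{eq:countfree} and~\eqref{eq:sR}, equality holds and $C$ is a rigid block. Reversing the deletions shows that $R\subseteq C^+$. Since $C$ is a rigid block, so is $C^+$, and therefore $R=C^+$. We have shown that all assertions of (b) hold whenever $R\ne\emptyset$.

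If $R\ne\emptyset$, the core is rigid, so $m\ge\tau$. If $R=\emptyset$, then (B2) and (B3) give the assertions of (a). This cannot happen at time $\tau$, where $s(G)=0$ and~\eqref{eq:countfree} would make $C$ a rigid block with at least four vertices. By (B3) it cannot happen later either. This proves (a) and (b).

If $G_\tau$ had a nonzero stress, this stress would use the last edge and lie in $R$. Then $R$ would already be a rigid block of $G_{\tau-1}$, which is impossible. So the core of $G_\tau$ is minimally rigid. Finally, \eqref{eq:late} gives $2\tau/n\ge c^*-o_p(1)$. For $c>c^*$, a.a.s.\ $s(G(c))\ge h(G(c))>0$ by~\eqref{eq:hlimit} below, and this gives the matching upper bound.\qed

\section{Proof of Theorem~\ref{thm:sliders}}\label{sec:sliders}

Let $q_d<1$. To verify (U), it suffices by Lemma~\ref{lem:bodies}(iii) to show that every body with at least $\alpha n$ vertices contains $\gamma n$ sliders. This is trivial if $q_d=0$, so let $q_d>0$.

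The $n'=(q_d+o_p(1))n$ vertices of type $d$ induce a random graph process $G'(c)$ without sliders, whose own time parameter is $cn'/n$. Let $C'(c)$ be its core, and let $c_d$ be the value of $c^*$ in the absence of sliders. The core appears strictly before $c_d$ (see Section~\ref{sec:lemma}). We can therefore fix $c_1<c_d/q_d$ such that $C'(c_1)$ a.a.s.\ has linear size, and we may assume $c_0\ge c_1$.

The edges at sliders are independent of $G'$. Hence there is $\gamma_0>0$ such that, a.a.s., at least $2\gamma_0n$ sliders have $d$ or more neighbours in $C'(c_1)$ at time $c_1$. By~\eqref{eq:CS}, we can choose $0<\kappa<c_d-q_dc_1$ so that a.a.s.\ any $\kappa n$ vertices meet at most $\gamma_0n$ edges of $G(c_0)$. Let $\zeta$ be given by Lemma~\ref{lem:important} for $G'$, with parameters $\alpha/2$ and $\kappa$.

Suppose that a body $A$ of $G(c)$, with $c\le c_0$ and $|A|\ge\alpha n$, has fewer than $\gamma n$ sliders. Let $S$ be its set of vertices of type $d$. If $\gamma\le\gamma_0$ is small enough, then $|S|\ge\alpha n/2$ and $\ex(S)\ge-\zeta n'$, by Corollary~\ref{cor:approx}(i) and~\eqref{eq:CS}. Lemma~\ref{lem:important}(a) shows that $c\ge c_1$ and that $S\cap C'(c)$ has linear size. By Theorem~\ref{thm:core} there are two cases.
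\begin{itemize}
\item $C'(c)$ is a rigid block. Then $C'(c)\subseteq A$ by Lemma~\ref{lem:bodies}(ii).
\item $G'(c)$ has no nonzero stress. Then $h(G'(c))=0$, and Lemma~\ref{lem:important}(b) with $U=S$ gives $|C'(c)\setminus A|\le\kappa n$.
\end{itemize}
In both cases $A$ misses at most $\kappa n$ vertices of $C'(c_1)$. So at least $\gamma_0n$ sliders have $d$ neighbours in $A$, and they belong to $A$ by Lemma~\ref{lem:bodies}(i). This contradiction proves (U).

By Proposition~\ref{prop:backbone}, a.a.s.\ every graph $G$ of the process has a backbone $R$. By~\eqref{eq:count}, (B2) and (B1),
\[
h(G)\le s(G)=s(G[R])=\ex(R)\le h(G).
\]
This proves (a), and shows that $R\subseteq T=T(G)$. Moreover $s(G[T])\le s(G)=\ex(T)$, so $T$ is a pinned block. By (B3), $T=R$, which proves (b).\qed

\section{Proof of Theorems~\ref{thm:size} and~\ref{thm:cont}}\label{sec:size}

As in~\cite{BLM}, we apply Theorem~3 of Lelarge~\cite{Lelarge} to the vertex--edge incidence graph. In that case it reads as follows.

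\begin{theorem}[Lelarge]\label{thm:lelarge}
Let $H_n$ be random graphs on $n$ vertices with types in $\{1,\dots,d\}$. Suppose that they converge locally in probability to the unimodular Galton--Watson tree whose root has degree and type distributed as $(\Delta,t)$, and that their average degree tends to $\bar\Delta=\E\Delta\in(0,\infty)$. Put
\begin{align*}
y(x)&=\E\bigl[\Delta\,\mathbf 1\{\Bin(\Delta-1,x)\ge t\}\bigr]/\bar\Delta,\\
\Lambda(x)&=\tfrac12\bar\Delta\,y(x)^2-\E\bigl[t\,\mathbf 1\{\Bin(\Delta,x)>t\}\bigr].
\end{align*}
Then $h(H_n)/n\to\max_{x\in[0,1]}\Lambda(x)$ in probability.
\end{theorem}

We use an equivalent form of the limit. The function $\E(\Bin(\Delta,x)-t)^+$ has derivative $\bar\Delta y(x)$, so it is convex. Put
\begin{equation}\label{eq:Psi}
\Psi(x)=\E(\Bin(\Delta,x)-t)^+-\tfrac12\bar\Delta x^2 .
\end{equation}
Then $\Lambda(x)=\Psi(x)+\frac12\bar\Delta(x-y(x))^2$, and convexity gives $\Lambda(x)\le\Psi(y(x))$. So $\Lambda$ and $\Psi$ have the same maximum. For $G(c)$ we have $\Psi(x)=\Phi_c(cx)$, and the maximizers of $\Phi_c$ lie in $[0,c]$. Hence
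\begin{equation}\label{eq:hlimit}
h(G(c))/n\to\phi(c)\quad\text{in probability.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
The ratio $2\psi(\xi)/\xi^2$ is positive and continuous, tends to $q_1$ at $0$, tends to $0$ at infinity, and has supremum $1/c^*$. We have $\xi_+(c^*)>0$ exactly when this supremum is attained, that is, when the ratio is at least $q_1$ somewhere. This proves the criterion and settles the case $q_1=0$. If $q_1=\max_jq_j$, then $\psi'(\xi)<q_1\sum_{j\ge1}Q(\xi,j)=q_1\xi$. If $q_2>q_1$, we use the expansion $\psi'(\xi)=q_1\xi+(q_2-q_1)\xi^2/2+O(\xi^3)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Both $R_n$ and $R_n^C$ are monotone in $c$, so we may assume that $c$ is regular, with maximizer $\xi$. Then $\phi$ is differentiable at $c$, with $\phi'(c)=\xi^2/(2c^2)$.

First, a.a.s.\ the backbone of $G(c)$ is $T=T(G(c))$. For $q_d<1$ this was shown in Section~\ref{sec:sliders}. For $q_d=1$ we have $c\ne c^*$ by Theorem~\ref{thm:cont}. If $c<c^*$, there is no nonzero stress, so all nonempty sets have negative excess, and both sets are empty. If $c>c^*$, then $\ex(T)>0$ by~\eqref{eq:hlimit}. Now \eqref{eq:countfree} and~\eqref{eq:sR} show that $T$ is a rigid block and that $\ex(R)=\ex(T)$. Hence $T=R$.

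A new edge raises $h$ by one if it falls inside $T$, and otherwise leaves $h$ unchanged. In either case $T$ does not shrink. During the first $O(n)$ steps, the first case has conditional probability $|T|^2/n^2+O(1/n)$. A time interval of length $\rho$ contains $\rho n/2+o_p(n)$ steps. By Azuma's inequality and~\eqref{eq:hlimit},
\[
\frac{\phi(c)-\phi(c-\rho)}\rho-o_p(1)\le\frac{|T(G(c))|^2}{2n^2}\le\frac{\phi(c+\rho)-\phi(c)}\rho+o_p(1).
\]
Letting $\rho\to0$ gives $|T(G(c))|/n\to\xi/c$. By (B1) and (B3), $R_n(c)/n\to\xi/c$.

Without sliders, rigid graphs are connected. For $q_d<1$, take a regular $c'<c$ and put $T'=T(G(c'))$. Each component of $G(c')[T']$ is pinned, so it contains a cycle. For fixed $j$, only $o_p(n)$ vertices are within distance $j$ of a cycle of length at most $j$. Thus all but $o_p(n)$ vertices of $T'$ lie in at most $n/j$ components.

Fix $\kappa>0$. The probability that these components can be split into two groups, each with at least $\kappa n$ vertices and with no edge of $G(c)$ between them, is at most $2^{n/j}\ee^{-(c-c')\kappa^2n}$. This tends to $0$ if $j$ is large. So a.a.s.\ one component of $G(c)[T']$ misses at most $4\kappa n$ vertices of $T'$, and this component is a pinned block. Letting $\kappa\to0$ and $c'\to c$ gives $R_n^C(c)/n\to\xi/c$.
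\end{proof}

\section{Proof of Theorem~\ref{thm:closure}}\label{sec:closure}

The second assertion was proved in Section~\ref{sec:size}. Put $c_0=c+1$. Choose a regular $c'\in(c,c_0)$, and write $G=G(c)$, $G'=G(c')$, $T=T(G)$ and $T'=T(G')$. A.a.s.\ $T$ and $T'$ are the backbones. If $c'$ is close enough to $c$, then a.a.s.\ $|T'\setminus T|\le\eps n/8$.

All pairs inside $T$ are implied. Suppose that $G$ implies a non-edge $f\not\subseteq T$. Let $\omega$ be a stress of $G+f$ with $\omega_f\ne0$, and let $V_0$ consist of $T$ and the vertices of the support of $\omega$.

We first show that $|V_0\setminus T|>\eps n/4$. Otherwise, by Corollary~\ref{cor:almost} and (B3), $T$ is a body of $G[V_0]$, and it is the frozen set if $q_d<1$. The same holds for $G[V_0]+f$, which has the same flexes. Apply Lemma~\ref{lem:degrees} to this graph with $\cA=\{T,F\}$. Here $X=\emptyset$, and $B\ne\emptyset$ because $f\in Z$. A vertex of $B$ has at most $d-1$ neighbours in $T$, hence at least two in $B$. So $|B|\ge3$.

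We now repeat the count of Lemma~\ref{lem:gap}, allowing for the edge $f$. Since $4|B|-1>\frac87\cdot3|B|$, we still have $|Y|\le2|B|$. The set $V(Z)$ then has at most $3|B|$ vertices and spans at least $|V(Z)|+|B|/2-1$ edges of $G$. Thinness forces $|B|\le14$. We have found at most $42$ vertices spanning more edges than vertices, and a.a.s.\ $G$ has no such set.

So the support of $\omega$ has more than $\eps n/8$ vertices outside $T'$, and more than $\eps n/16$ pairs not inside $T'$. Let $E'$ be the set of edges of $G'$ not inside $T'$. By (B1), every flex of $G'[T']$ extends to $G'$. By (B2), the flexes of $G'$ that vanish on $T'$ therefore form a space of dimension $t(V\setminus T')-|E'|$. In other words, the forms of $E'$ are independent on the motions that vanish on $T'$.

On these motions $\omega$ gives a nontrivial relation among the forms of $E'\cup\{f\}$. This relation is unique up to a scalar, so its support is determined by $G'$ and $f$. All its pairs other than $f$ belong to $G$. Given $G'$, each edge belongs to $G$ independently with probability $c/c'$. Hence, up to $o(1)$, the probability that such an $f$ exists is at most $n^2(c/c')^{\eps n/16-1}=o(1)$.\qed

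\section{Proof of Lemma~\ref{lem:important}}\label{sec:lemma}

Let $q_d=1$; we may assume $c_0>c^*$. From the earlier sections we use only Lemma~\ref{lem:thin} and Theorem~\ref{thm:lelarge}, in the forms~\eqref{eq:Psi} and~\eqref{eq:hlimit}.

The function $\psi''(\xi)=\PP(\Poi(\xi)=d-1)$ is unimodal and vanishes at $0$ and at infinity. For $c\ge c^*$ the function $\Phi_c$ has a positive maximizer, so $\Phi_c'$ takes positive values. The latter remains true on an interval $I=[c^*-\beta_0,c_0+1]$ with $\beta_0>0$. For $c\in I$, the derivative $\Phi_c'$ thus has exactly two positive zeros, both simple. The larger one, $\xi=\xi(c)$, is continuous in $c$, and
\begin{equation}\label{eq:mu}
\mu(c):=c\,\PP(\Poi(\xi)=d-1)=1+c\,\Phi_c''(\xi)<1 .
\end{equation}
The only possible maximizers of $\Phi_c$ are $0$ and $\xi$.

We use the following known facts~\cite{PSW,JL,CW}. Let $c\in I$. For each $j\ge d+1$ the core has $\PP(\Poi(\xi)=j)n+o_p(n)$ vertices of degree $j$, and it has $m_C=\xi^2n/(2c)+o_p(n)$ edges. Given its vertex set and its degrees $(d_v)$, the core of $G(c)$ or of $G_m$ is a uniform simple graph with these degrees.

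The number of core edges and the number of core vertices of degree at least $j$ are monotone in $c$, so these estimates hold uniformly on $I$. A.a.s.\ $\sum_vd_v^2=O(n)$ throughout. The pairing model with these degrees is then simple with probability bounded away from zero~\cite{Janson}, so we may bound probabilities in that model, losing a constant factor.

We take $\beta\le\beta_0$ so small that $G(c_0)$ is a.a.s.\ $2\beta n$-thin. It will be decreased further in the proof of (c).

\begin{proof}[Proof of \textup{(a)}]
We may assume $\alpha\le\beta$ and $\kappa<c^*$. If such a set $S$ exists before time $c^*-\kappa$, then one exists at that time. By time $c^*$ it a.a.s.\ gains at least $\alpha^2\kappa n/3$ edges. For $\zeta<\alpha^2\kappa/3$ this contradicts~\eqref{eq:hlimit}, as $\phi(c^*)=0$.

Delete the vertices of $S\setminus C$ one at a time, each having at most $d$ neighbours left. The excess never decreases. By thinness, a set of size between $\alpha n$ and $2\beta n$ has excess at most $-\frac67\alpha n$. So if $\zeta<\frac67\alpha$, the size never enters this range, and $|S\cap C|\ge\beta n$.
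\end{proof}

For (b) we need two auxiliary lemmas. The first is a standard expansion estimate.

\begin{lemma}\label{lem:expansion}
Fix $c\in I$ and $\kappa>0$. There is $\lambda>0$ such that a.a.s.\ every $S\subseteq C$ with $|S|,|C\setminus S|\ge\kappa n$ has $e(S,C\setminus S)\ge\lambda n$.
\end{lemma}
\begin{proof}
Let $S$ carry a fraction $x$ of the $2m_C$ half-edges. Then $x$ is bounded away from $0$ and $1$. Put $\mathcal H(x)=-x\log x-(1-x)\log(1-x)$. In the pairing model, exactly $b$ edges leave $S$ with probability
\[
2^b\binom{m_C}b\binom{m_C-b}{xm_C-b/2}\Big/\binom{2m_C}{2xm_C}.
\]
For $b\le\lambda n$ and small $\lambda$, this is at most $\exp(-\frac56m_C\mathcal H(x))$.

All degrees are at least $3$, so $\prod_{v\in C}(x^{d_v/3}+(1-x)^{d_v/3})\le1$. Each set with fraction $x$ contributes $\exp(-\frac23m_C\mathcal H(x))$ to the expansion of this product. There are thus at most $\exp(\frac23m_C\mathcal H(x))$ such sets, and a union bound finishes the proof.
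\end{proof}

\begin{lemma}\label{lem:boundary}
Fix $c\in[c^*,c_0]$ and $\lambda>0$. There is $\zeta>0$ such that a.a.s.\ every $U$ with $\ex(U)\ge h(G(c))-\zeta n$ has $e(U\cap C,C\setminus U)\le\lambda n$.
\end{lemma}
\begin{proof}
Since $\ex(U\cap C)\ge\ex(U)$, we may assume $U\subseteq C$. Among the eligible sets choose $U$ with the largest boundary $\partial=e(U,C\setminus U)$.

Mark each edge of the core independently with a small probability $\rho$, and assign each marked edge to a uniformly chosen endpoint. Let $j_v$ be the number of edges assigned to $v$. Let $H$ be the graph on $V$ formed by the unmarked core edges, with types
\[
t'(v)=\max(d-j_v,1)=d-j_v+(j_v-d+1)^+ .
\]
Apart from the last term, a marked edge inside $U$ does not change the excess of $U$, and a boundary edge assigned to its endpoint in $U$ raises it by one. The last terms sum to at most $\sum_v\binom{j_v}2=O(\rho^2)n+o_p(n)$. Hence
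\begin{equation}\label{eq:lower}
h(H)\ge(\phi(c)-\zeta)n+\tfrac12\rho\,\partial-O(\rho^2)n-o_p(n).
\end{equation}

The graph $H$ satisfies the hypotheses of Theorem~\ref{thm:lelarge}, with $\bar\Delta=(1-\rho)\xi^2/c$. In~\eqref{eq:Psi}, replacing $t'(v)$ by $d-j_v$ can only increase $\Psi(x)$. After this change, each core edge at the root is counted independently with probability $z=(1-\rho)x+\rho/2$. Degrees at most $d$ contribute nothing, so the expectation equals $\psi(\xi z)$. Therefore
\[
\Psi(x)\le\psi(\xi z)-(1-\rho)\frac{\xi^2x^2}{2c}\le\Phi_c(\xi z)+\frac{\xi^2}{2c}\cdot\frac\rho{1-\rho}\,z(1-z).
\]
As $\rho\to0$, the maximizers $z\in[0,1]$ of the right side approach $\{0,1\}$, where $z(1-z)$ vanishes. So $h(H)\le(\phi(c)+o(\rho))n+o_p(n)$. Comparing this with~\eqref{eq:lower}, for small $\rho$ and $\zeta=\rho^2$, gives $\partial\le\lambda n$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
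For $S\subseteq U$ we have
\[
e(S\cap C,C\setminus S)\le e(U\cap C,C\setminus U)+e(S,U\setminus S).
\]
Fix $c_1\in[c^*,c_0]$. By the two lemmas, there is $\zeta_1>0$ such that a.a.s.\ the following holds in $G(c_1)$: if $|S\cap C|\ge\beta n/2$, $\ex(U)\ge h-2\zeta_1n$ and $e(S,U\setminus S)\le2\zeta_1n$, then $|C\setminus S|\le\kappa n/2$.

A.a.s., for all $c$ in a small open neighbourhood of $c_1$, the graphs $G(c)$ and $G(c_1)$ differ in at most $\zeta_1n/2$ edges, and their cores differ in at most $\min(\beta,\kappa)n/2$ vertices. Together with (a), this proves (b) in that neighbourhood for small $\zeta$. Finitely many such neighbourhoods cover $[c^*,c_0]$, and hence $[c^*-\kappa',c_0]$ for some $\kappa'>0$. Smaller values of $c$ are excluded by (a), applied with $\kappa'$.
\end{proof}

\begin{proof}[Proof of \textup{(c)}]
Let $B\subseteq C$ be a minimal set that meets fewer than $d|B|$ edges of $G[C]$, with $b=|B|\le\beta n$. Write $k_v$ for the degree of $v$ in $G[B]$, and put $e(B)=b+r$. Minimality gives $k_v\ge2$ for all $v\in B$, and thinness gives $r\le b$. Since $\sum_{v\in B}d_v-e(B)<db$, we have
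\begin{equation}\label{eq:constraints}
0\le\sum_{v\in B}(d_v-d-1)<r,\qquad\sum_{v\in B}(k_v-2)=2r .
\end{equation}
In particular $r\ge1$.

We count such sets at a fixed step $m$, given the degrees. Put $m'=m_C-2\beta n$. In the pairing model, a given set of $2(b+r)$ half-edges is paired within itself with probability at most $(b+r)!/m'^{\,b+r}$. For $0<\sigma\le1/2$ put
\[
\Sigma=\sum_{v\in C}\sum_{j\ge2}\binom{d_v}j\sigma^{(j-2)+(d_v-d-1)} .
\]
By~\eqref{eq:constraints}, the exponents of $\sigma$ attached to the vertices of $B$ add up to at most $3r$. So the expected number of sets with given $b$ and $r$ is at most
\[
\sigma^{-3r}\,\frac{\Sigma^b}{b!}\cdot\frac{(b+r)!}{m'^{\,b+r}}\le\Bigl(\frac\Sigma{m'}\Bigr)^b\Bigl(\frac{2b}{\sigma^3m'}\Bigr)^r .
\]

Let $n_{d+1}$ be the number of core vertices of degree $d+1$. Then
\[
\Sigma\le Dn_{d+1}+2^{d+2}\sigma n,\qquad Dn_{d+1}/m_C=\mu(c)+o_p(1),
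\]
uniformly on $I$. By~\eqref{eq:mu} we can choose $\sigma$, and then $\beta$, so that a.a.s.\ at all times in $I$ we have $\Sigma/m'\le\mu_1$ for a constant $\mu_1<1$, and $2\beta n/(\sigma^3m')\le1/2$.

For such degrees, a set $B$ with $b\ge b_0$ exists at step $m$ with probability $O(n^{-1}\sum_{b\ge b_0}b\mu_1^b)$. There are $O(n)$ steps, so the probability that one ever exists is $O(\sum_{b\ge b_0}b\mu_1^b)+o(1)$. For fixed $b_0$, a.a.s.\ no set of fewer than $b_0$ vertices spans more edges than vertices in $G(c_0)$. Letting $b_0\to\infty$ completes the proof.
\end{proof}

\end{document}
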